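\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\hq}{\widehat{q}}
\newcommand{\KL}{\mathcal{D}_{\mathrm{KL}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{Near-Optimal Domain Sparsification for\\ Fractionally Log-Concave Distributions via Adaptive Noise}
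\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Domain sparsification reduces the task of sampling a $k$-subset of $[n]$ to sampling problems on far fewer than $n$ elements. For strongly Rayleigh distributions, $\Ot(k)$ elements suffice once the marginals are known.\footnote{The parameter $\alpha$ is a constant throughout, and all implicit constants may depend on it. The notation $\Ot(\cdot)$ hides powers of $\log(n/\epsilon)$, where $\epsilon$ is the sampling error.} For the much larger class of $\alpha$-fractionally log-concave distributions, which allows strong positive correlations, the best known bound is $n^{1-\alpha}\poly(k)$. Anari, Derezi\'nski, Vuong, and Yang conjectured that marginals of order about $1/\alpha$ bring this down to $\poly(k)$.

We prove this conjecture, and we reach a nearly optimal domain size. Given approximate marginals of order $\ell=\lfloor 1/\alpha\rfloor$ and one stored sample, each further approximately independent sample costs $\Ot(1)$ calls to a sampler for external fields supported on $\Ot(k)$ elements. From a worst-case starting set, $O(\log(1/\epsilon))$ calls on $O(k^{2\ell})$ elements suffice. The order $\ell$ cannot be lowered. As an application, after $\Ot(n^\omega)$ preprocessing, every nonsymmetric determinantal point process of expected size $k$ can be sampled in time $\Ot(k^\omega)$ per sample, with no assumption on rank or conditioning.

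The sparsifier hides the current set in a stream of noise whose rates react to what has already appeared in the stream. The noise thereby imitates the positive correlations of the distribution, while the posterior remains an external field.
\end{abstract}

\section{Introduction}

Let $\mu$ be a distribution on subsets of $[n]$ whose samples have size about $k\ll n$. When many samples are needed, it is natural to preprocess $\mu$ once and then pay for each sample an amount that depends on $k$ and hardly on $n$. Domain sparsification does this by using the marginals of $\mu$ to select a small random part of the ground set, and running a baseline sampler on that part only.

This approach began with determinantal point processes \cite{Der19,DCV19}. Anari and Derezi\'nski \cite{AD20} extended it to distributions with log-concave generating polynomials, with domains of size $O(k^2)$. Anari, Liu, and Vuong \cite{ALV22} then obtained domains of nearly linear size for strongly Rayleigh distributions.

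Neither class allows strong positive correlations. The standard class that does is that of $\alpha$-\emph{fractionally log-concave} ($\alpha$-FLC) distributions \cite{AASV21}. These are the distributions that are spectrally independent, with constant $1/\alpha$, under every external field. Here sparsification meets an obstacle. Fix a perfect matching on $[n]$, and let $S$ be the union of $k/2$ of its edges, chosen uniformly. This distribution is $1/2$-FLC and has uniform marginals, yet about $\sqrt n$ random elements must be drawn before they contain a single edge. Anari, Derezi\'nski, Vuong, and Yang \cite{ADVY22} proved that $n^{1-\alpha}\poly(k)$ elements always suffice. They conjectured a positive answer to the following question, with domain size $\poly(k)$.
\begin{quote}
Do the marginals $\P_{S\sim\mu}[A\subseteq S]$ of sets $A$ of size about $1/\alpha$ remove the polynomial dependence on $n$?
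\end{quote}
We show that they do, and that the domain can even be made nearly linear in $k$. No smaller domain is possible, up to logarithmic factors, since the domain has to contain the sample.

\begin{theorem}[Informal, see Theorems~\ref{thm:main} and~\ref{thm:cold}]
Let $\mu$ be $\alpha$-FLC. After a preprocessing step that estimates the marginals of order $\lfloor1/\alpha\rfloor$ and stores one sample, each new sample from $\mu$ costs $\Ot(1)$ samples from external fields of $\mu$ supported on $\Ot(k)$ elements.
\end{theorem}

\paragraph{Nonsymmetric determinantal point processes.}
A real matrix $L$ with $L+L^\top\succeq0$ defines the distribution $\mu(S)\propto\det L_{S,S}$, called a nonsymmetric determinantal point process (NDPP). These models were introduced to express attraction between items as well as repulsion \cite{GBDK19}. The known samplers with running time polylogarithmic in $n$ need a low-rank kernel. Their cost is exponential in the rank \cite{HGGDK22}, or polynomial in the rank and in a condition number \cite{HGDK22}. We obtain time $\Ot(k^\omega)$ per sample for every kernel, which matches the per-sample bound of \cite{ALV22} for symmetric kernels.

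\paragraph{Matchings and constrained distributions.}
Fixed-size NDPPs and the vertex sets of random matchings of a fixed size are $1/2$-FLC, by a recent theorem of Anari \cite{Ana26}. That theorem improved the domain size for both families from $n^{3/4}\poly(k)$ to $n^{1/2}\poly(k)$. With pairwise marginals we obtain $\Ot(k)$. Our results also cover strongly Rayleigh distributions under a constant number of partition constraints \cite{AASV21}.

\subsection{Sampling algorithm}

Put $r=1/\alpha$ and $\ell=\lfloor r\rfloor$. Call a set $A\subseteq[n]$ \emph{small} if $1\le|A|\le\ell$. Write $q(A)=\P_{S\sim\mu}[A\subseteq S]$ and $x^A=\prod_{i\in A}x_i$. For $w\in\R^n_{\ge0}$, the external field $w\star\mu$ is the distribution proportional to $\mu(S)w^S$.

\begin{definition}
A \emph{marginal table} is a function $\hq$ on small sets such that
\[
q(A)\le\hq(A)\le 2q(A)+n^{-|A|}\quad\text{for all small }A,\qquad \hq(\{j\})\ge 1/n\quad\text{for all }j.
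\]
\end{definition}

We store the table with prefix sums, which takes $O(n^\ell)$ time. Then for any $B$ with $|B|<\ell$, we can draw $j\notin B$ with probability proportional to $\hq(B+j)$ in $O(\log n)$ time. Running times count arithmetic operations on real numbers.

\begin{algorithm}[One round, with noise level $t\ge1$ and cap $s$]\label{alg}
The input is a set $S$ in the support of $\mu$.
\begin{enumerate}
\item Set $Y=w=0\in\R^n$. Give each $j\in S$ an independent uniform time in $[0,1]$.
\item Let time run from $0$ to $1$. At every moment define
\[
\rho_j=t\cdot\max\bigl\{\hq(B+j)\,Y^B : j\notin B,\ 0\le|B|<\ell\bigr\}.
\]
Each $j\in[n]$ has \emph{noise arrivals} at rate $\rho_j$. Each $j\in S$ also has a \emph{planted arrival} at its assigned time. At an arrival of $j$ of either kind, set
\[
w_j\leftarrow w_j+1/\rho_j,\qquad Y_j\leftarrow t/\rho_j .
\]
\item If the number of arrivals exceeds $s$, stop and return $S$. Otherwise return a sample from $w\star\mu$.
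\end{enumerate}
\end{algorithm}

The last step is the only one that accesses $\mu$. We refer to it as a \emph{call on a domain of size $s$}. In the matching example, every element starts with rate about $tk/n$. As soon as an element arrives, the rate of its partner jumps to about $t$. The noise thus consists mostly of whole edges, which conceal the edges of $S$.

\subsection{Our results}

\begin{theorem}[Nearly linear domains]\label{thm:main}
Let $\mu$ be an $\alpha$-FLC distribution on subsets of $[n]$ with $\E_\mu|S|\le k$, where $k\ge1$. Suppose a marginal table is given. For $0<\epsilon<1/2$ there are parameters
\[
t=O\bigl(\log^2\tfrac n\epsilon\bigr),\qquad s=O\bigl((k+\log\tfrac n\epsilon)\log^{2\ell}\tfrac n\epsilon\bigr),\qquad R=O\bigl(\log^2\tfrac n\epsilon\bigr)
\]
with the following property. Let $S_0\sim\mu$, and obtain $S_{i+1}$ from $S_i$ by $R$ rounds of Algorithm~\ref{alg}. Then for every $M$, the law of $(S_0,\dots,S_M)$ is within total variation distance $M\epsilon$ of $\mu^{\otimes(M+1)}$. Each round makes at most one call on a domain of size $s$, and takes $\Ot(k^\ell)$ additional expected time.
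\end{theorem}

With more noise, the same algorithm mixes from every starting set, and the domain size does not involve $n$ at all. This is the statement conjectured in \cite{ADVY22}. It can also be used to produce $S_0$.

\begin{theorem}[Worst-case start]\label{thm:cold}
Let $\mu$ be an $\alpha$-FLC distribution on $\binom{[n]}k$ with a marginal table. There are $t=O(k)$ and $s=O(k^{2\ell})$ for which the transition matrix $P$ of Algorithm~\ref{alg} has stationary distribution $\mu$ and satisfies
\[
P(S,S')\ge\mu(S')/8\qquad\text{for all }S,S'\text{ in the support of }\mu.
\]
Hence $O(\log(1/\epsilon))$ rounds from any starting set in the support give total variation error at most $\epsilon$. Each round takes $\poly(k)\log n$ expected time besides its call.
\end{theorem}

In the two corollaries, the joint law of $M$ outputs is within $O(M\epsilon)$ of that of independent samples. We let $\omega\ge2$ be any exponent for which $n\times n$ matrices can be multiplied in $\Ot(n^\omega)$ operations.

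\begin{corollary}[Sampling NDPPs]\label{cor:ndpp}
Let $L\in\R^{n\times n}$ satisfy $L+L^\top\succeq0$, and let $k\ge1$ bound the expected size of its NDPP. We can output $M$ samples in expected time $\Ot(n^\omega+Mk^\omega)$.
\end{corollary}

\begin{corollary}[Sampling with an evaluation oracle]\label{cor:oracle}
Let $\mu$ be $\alpha$-FLC on $\binom{[n]}k$, with oracle access to its unnormalized density. After a preprocessing step that uses $\Ot(n^\ell)$ samples from $\mu$, each further sample costs $\Ot(k^{2\lceil1/\alpha\rceil})$ expected time and queries.
\end{corollary}

Finally, marginals of lower order do not suffice.

\begin{proposition}[The order $\ell$ is necessary]\label{prop:lower}
Let $\ell\ge2$. Consider an algorithm that is given a sample $S_0\sim\mu$ and all marginals of order less than $\ell$, makes $Q$ adaptive calls on domains of size $s$, and outputs $S_1$. Suppose that for every $\alpha$-FLC $\mu$ on $\binom{[n]}{\ell}$, the law of $(S_0,S_1)$ is within total variation distance $1/4$ of $\mu\otimes\mu$. Then $Qs^\ell=\Omega(n)$.
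\end{proposition}

\begin{remark}
Theorem~\ref{thm:main} needs its stationary start; we do not prove worst-case mixing with domains of size $\Ot(k)$. For strongly Rayleigh distributions, \cite{ALV22} needs no stationary start, accepts arbitrary marginal overestimates, and loses no logarithms in the domain size. Also, the conjecture in \cite{ADVY22} is informal. It provides estimates of all the marginals and an oracle for independent draws from them. We use conditional draws, whose data structure is built from those estimates in one pass.
\end{remark}

\subsection{Techniques and comparison to prior work}

\paragraph{Adaptive noise.}
The chains in \cite{AD20,ADVY22,ALV22} add noise to the current set and resample from the posterior. Their noise is chosen nonadaptively, one element at a time. One could add whole random sets of size $\ell$, but then the posterior is no longer an external field. Our rates depend on the past arrivals, without regard to which of them were planted. Any rule of this kind gives a posterior that is an external field (Lemma~\ref{lem:posterior}), so we are free to design the rule. We raise $Y_j$ greedily, as far as the constraints $\hq(A)Y^A\le1$ permit. This is loosely analogous to online row sampling \cite{CMP16}. The posteriors form a localization process in the sense of Chen and Eldan \cite{CE22}, which we treat information-theoretically, following El Alaoui and Montanari \cite{EM22}.

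\paragraph{Low-order marginals control the others.}
Suppose that $q(A)x^A$ is bounded for all small $A$. Fractional log-concavity then bounds it for larger sets too (Lemma~\ref{lem:extension}). Theorem~\ref{thm:cold} combines this fact with a lower bound on transition probabilities by the reciprocal of an expected partition function, an idea taken from \cite{ADVY22}.

\paragraph{Concentration of marginals.}
Like \cite{ALV22}, we use martingales to show that posterior marginals stay small, and deduce entropy contraction. The argument there relies on negative correlation. For us, a single arrival can multiply a marginal by a power of $n$. We therefore follow the marginals of all small sets together, each scaled by the largest weight that the greedy constraints still allow it. An arrival that inflates a marginal also tightens the constraints, so the scaled quantity has only small upward jumps. Bounding these jumps involves sets of size $\ell+1$, and Lemma~\ref{lem:extension} closes the argument. The quadratic variation is controlled by a Hellinger bound on the effect of conditioning (Lemma~\ref{lem:hellinger}).

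\paragraph{Size of the domain.}
Since arrivals raise the rates, the noise could in principle proliferate. To rule this out, we run a second, slower localization on the same arrivals. Its marginals sum to about $k$, and they dominate the noise rates up to a factor $O(t^\ell)$.

\subsection{Organization}
Section~\ref{sec:prelim} collects the facts we need about FLC distributions and about the arrival process. Section~\ref{sec:entropy} proves entropy contraction, using a concentration theorem that is proved in Section~\ref{sec:conc}. Section~\ref{sec:cold} treats worst-case starting sets. Section~\ref{sec:proofs} completes the proofs of the main results, and Section~\ref{sec:defer} proves three lemmas from Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

We assume $n\ge2$. The letters $C,c$ denote positive constants that depend only on $\alpha$ and may change from line to line. The generating polynomial of $\mu$ is $g(v)=\sum_S\mu(S)v^S$. For $v\in\R^n_{>0}$ put
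\[
m_v(A)=\partial_Ag(v)/g(v),\qquad\text{so that}\qquad \P_{v\star\mu}[A\subseteq S]=v^Am_v(A),\qquad m_{\one}=q.
\]
We write $m_v(j)$ for $m_v(\{j\})$, and set $m_v(A+j)=0$ when $j\in A$. For another distribution $\nu$, the same quantities are denoted $m^\nu_v$.

Let $\phi(a,b)=a\log(a/b)-a+b$. This function is homogeneous of degree one and equals $\sup_{u>0}\,(a\log u-b(u-1))$. For $\rho\ge0$ it satisfies
\begin{equation}\label{eq:phi}
\frac{(a-b)^2}{2\max(a,b)}\le\phi(a,b)\le\frac{(a-b)^2}{b},\qquad \phi(a,b)\ge a-2b,\qquad \phi(\rho+a,\rho+b)\le\phi(a,b).
\end{equation}

\subsection{Fractionally log-concave distributions}

For $\alpha\in(0,1]$, the distribution $\mu$ is $\alpha$-FLC if $\log g(z_1^\alpha,\dots,z_n^\alpha)$ is concave on $\R^n_{>0}$ \cite{AASV21}. Computing the Hessian shows that this is equivalent to
\begin{equation}\label{eq:cov}
\Cov_{v\star\mu}(\one_S)\preceq r\diag(p)\qquad\text{for all }v\in\R^n_{>0},
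\end{equation}
where $p$ is the vector of single-element marginals of $v\star\mu$. By taking limits, \eqref{eq:cov} is inherited under conditioning on $A\subseteq S$ and under fields with zero entries. From now on $\mu$ is $\alpha$-FLC.

The next three lemmas hold for every $v\in\R^n_{>0}$ and are proved in Section~\ref{sec:defer}. The first is the entropic independence of \cite{AJKPV21}, in a form that does not assume a fixed set size.

\begin{lemma}[Entropic independence]\label{lem:ei}
We have $\log\E_\mu e^{\alpha|S|}\le2\alpha\E_\mu|S|$. For every distribution $\nu$ supported within the support of $\mu$,
\[
\sum_j v_j\,\phi\bigl(m_v^\nu(j),m_v(j)\bigr)\le r\,\KL(v\star\nu\,\|\,v\star\mu).
\]
\end{lemma}

\begin{lemma}[Effect of conditioning]\label{lem:hellinger}
Let $A$ be small with $m_v(A)>0$. Put $m_j=m_v(j)$ and $b_j=m_v(A+j)/m_v(A)$. Then, with $0/0=0$,
\[
\sum_j v_j\frac{(b_j-m_j)^2}{\max(b_j,m_j)}\le C.
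\]
\end{lemma}

\begin{lemma}[Extension to large sets]\label{lem:extension}
There is a constant $C_1\ge1$ such that the following holds. If $x\in\R_{\ge0}^n$ and $m_v(B)x^B\le2$ for all small $B$, then $m_v(A)x^A\le(C_1|A|)^{|A|}$ for every nonempty $A$.
\end{lemma}

\subsection{Point processes}

We use two standard facts. First, consider two laws for a point process on $[0,T]\times[n]$. Suppose their predictable intensities $\lambda_j$ and $\lambda'_j$ are bounded above and away from zero. By the likelihood formula for point processes \cite{Bre81}, their KL divergence equals
\begin{equation}\label{eq:kl}
\E\int_0^T\sum_j\phi(\lambda_j,\lambda_j')\,d\tau,
\end{equation}
with the expectation under the first law. Second, let $M$ be a martingale starting at $0$, with jumps of absolute value at most $b$ and predictable quadratic variation at most $V$. Freedman's inequality \cite[Lemma~2.1]{vdG95} gives
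\begin{equation}\label{eq:freedman}
\P\bigl[\sup\nolimits_\tau M_\tau\ge1\bigr]\le\exp\bigl(-1/(2V+2b)\bigr).
\end{equation}

\subsection{The trace and its posterior}

In the analysis, the arrival process runs up to time $1$ regardless of the cap. The \emph{trace} is the list of arrival times and arriving elements, without the labels ``noise'' and ``planted''. Let $\F_\tau$ be the trace up to time $\tau$. The vectors $Y$ and $\rho$ are functions of the trace. Define
\[
w_{\tau,j}=1-\tau+\sum_{\text{arrivals of $j$ up to time }\tau}1/\rho_j,
\]
where each $\rho_j$ is evaluated at the arrival. Thus $w_1$ is the field used by the algorithm.

Call $x\in\R^n_{\ge0}$ \emph{feasible} if $\hq(A)x^A\le1$ for all small $A$. Feasible vectors form a downward closed subset of $[0,n]^n$. Put
\[
y_j=t/\rho_j,\qquad \zeta_\tau(A)=\max\{x^A: x\text{ feasible},\ x\ge Y_\tau\}.
\]

\begin{lemma}\label{lem:greedy}
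The vector $Y_\tau$ is feasible and nondecreasing in $\tau$, and $\zeta_\tau(\{j\})=y_j$. From the first arrival of $j$ onwards, $\rho_j$ is constant and $Y_j=y_j$. Moreover,
\begin{equation}\label{eq:rates}
\frac tn\le\rho_j\le t\Bigl(2\max_{B\not\ni j,\ |B|<\ell}q(B+j)Y^B+\frac1n\Bigr)\le3t.
\end{equation}
\end{lemma}
\begin{proof}
If $Y$ is feasible, then $y_j$ is by definition the largest value to which $Y_j$ can be raised without losing feasibility. So updates preserve feasibility and never decrease $Y$, and $\zeta_\tau(\{j\})=y_j\ge Y_j$. As $Y$ grows, $y_j$ can only decrease. Once $Y_j=y_j$, both must therefore stay constant. For \eqref{eq:rates}, use the definition of the table, $Y^B\le n^{|B|}$, and $q(B+j)Y^B\le q(B)Y^B\le1$.
\end{proof}

For a multiset $W$, let $\P_W$ be the law of the process in which each member of $W$ gets its own planted arrival.

\begin{lemma}[Posterior]\label{lem:posterior}
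For a set $S$, the density of $\P_S$ with respect to $\P_\emptyset$ on $\F_\tau$ is $w_\tau^S$. If $W$ is the multiset union of $S$ and $S'$, the density of $\P_W$ on $\F_1$ is at most $w_1^Sw_1^{S'}$.

If $S\sim\nu$, then the law of $S$ given $\F_\tau$ is $w_\tau\star\nu$. For $\tau<1$, a given past arrival of $j$ is planted with conditional probability $m^\nu_{w_\tau}(j)/\rho_j$. Given the past trace, planted arrivals of $j$ occur at rate $m^\nu_{w_\tau}(j)$, so all arrivals of $j$ occur at rate $\rho_j+m^\nu_{w_\tau}(j)$.
\end{lemma}
\begin{proof}
Under $\P_\emptyset$, a trace on $[0,\tau]$ has density $\exp(-\int\sum_j\rho_j)$ times the product of the rates at its arrivals. Under $\P_W$, fix which arrivals are planted. The rates are the same functions of the trace as before. A planted arrival contributes its uniform density $1$ in place of its rate. A member of $W$ that has not yet arrived contributes $1-\tau$. The density ratio is therefore a sum, over assignments of distinct arrivals to members of $W$, of products of factors $1/\rho_j$ and $1-\tau$. For a set $S$ this sum is $w_\tau^S$. For the multiset union, dropping the distinctness requirement gives the upper bound.

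The posterior is now given by Bayes' rule. Given $j\in S$ and the trace, each term of $w_{\tau,j}$ is the true explanation with probability proportional to its size. Since $\P[j\in S\mid\F_\tau]=w_{\tau,j}m^\nu_{w_\tau}(j)$, and past arrivals of $j$ share the current value of $\rho_j$, the claim about past arrivals follows. Likewise, $j$ is in $S$ and still waiting with probability $(1-\tau)m^\nu_{w_\tau}(j)$. In that case it arrives at rate $1/(1-\tau)$.
\end{proof}

In particular, Algorithm~\ref{alg} preserves $\mu$ for every cap. Depending only on the trace, it either keeps $S$ or resamples $S$ from its posterior.

\section{Entropy contraction}\label{sec:entropy}

In this section and the next, $S\sim\mu$ and $\E|S|\le k$. Fix $0<\eta\le1/(2n)$ and put
\[
\Lambda=\log(1/\eta),\qquad T=1-\eta,\qquad t=C_2\Lambda^2,
\]
where $C_2$ is a sufficiently large constant. The following result is proved in Section~\ref{sec:conc}.

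\begin{theorem}[Concentration]\label{thm:conc}
\begin{enumerate}
\item[(a)] With probability at least $1-\eta$, we have $m_{w_\tau}(j)\le2\rho_j/t$ for all $j$ and all $\tau\le T$.
\item[(b)] With probability $1-O(n\Lambda^2\eta)$, there are at most $C(k+\Lambda)t^\ell$ arrivals in $[0,1]$.
\end{enumerate}
\end{theorem}

We state contraction in terms of mutual information. In this form the rare failure of (a) is measured under $\mu$ itself, and causes only a small additive error.

\begin{theorem}[Contraction]\label{thm:contraction}
Let $\xi$ be a finite-valued random variable, jointly distributed with $S\sim\mu$. Generate the trace from $S$ with fresh randomness. Then
\[
I(\xi;\F_1)\le\Bigl(1-\frac1{10r\Lambda}\Bigr)I(\xi;S)+O(n\Lambda\eta).
\]
\end{theorem}

\begin{proof}
Let $\nu$ be the conditional law of $S$ given $\xi$. Write $a_j=m^\nu_{w_\tau}(j)$ and $m_j=m_{w_\tau}(j)$, and put
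\[
K_\tau=\KL(w_\tau\star\nu\,\|\,w_\tau\star\mu),\qquad H_\tau=\E K_\tau=I(\xi;S\mid\F_\tau).
\]
By the chain rule, $H_0-H_\tau=I(\xi;\F_\tau)\ge0$. Also $\E[K_\tau\mid\F_\tau]\le n$, because this is a mutual information with a subset of $[n]$. Lemma~\ref{lem:posterior} and \eqref{eq:kl} give
\begin{equation}\label{eq:loss}
H_0-H_T=\E\int_0^T\sum_j\phi(\rho_j+a_j,\rho_j+m_j)\,d\tau .
\end{equation}
Since $w_{\tau,j}\ge1-\tau$, Lemma~\ref{lem:ei} gives
\begin{equation}\label{eq:eitau}
\sum_j\phi(a_j,m_j)\le rK_\tau/(1-\tau).
\end{equation}

Let $\gamma=1/(8r\Lambda)$. We may assume $t\ge16/\gamma$. Say that an arrival of $j$ before time $T$ is \emph{flagged} if $a_j>\gamma\rho_j$ just before it. The expected number of flagged planted arrivals is
\[
\beta=\E\int_0^T\sum_ja_j\one[a_j>\gamma\rho_j]\,d\tau.
\]
We bound the information lost from above, and the information kept from below, both in terms of $\beta$.

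\emph{Information lost.} Let $G_\tau\in\F_\tau$ be the event that $m_j\le2\rho_j/t$ for all $j$ at time $\tau$. Its complement has probability at most $\eta$. We split the terms of \eqref{eq:loss} into three groups.
\begin{itemize}
\item Terms for which $G_\tau$ fails. By \eqref{eq:phi} and \eqref{eq:eitau}, they contribute at most $\int_0^T rn\eta/(1-\tau)\,d\tau=rn\Lambda\eta$.
\item Terms for which $G_\tau$ holds and $a_j\le\gamma\rho_j$. Here $\max(a_j,m_j)\le\gamma\rho_j$, so by \eqref{eq:phi} the term is at most $(a_j-m_j)^2/\rho_j\le2\gamma\phi(a_j,m_j)$. By \eqref{eq:eitau}, they contribute at most $2\gamma r\Lambda H_0=H_0/4$.
\item Terms for which $G_\tau$ holds and $a_j>\gamma\rho_j$. Here $a_j>m_j$, and the term equals
\[
\int_{m_j}^{a_j}\log\frac{\rho_j+x}{\rho_j+m_j}\,dx\le a_j\log(1+a_j/\rho_j)\le3\Lambda a_j .
\]
We used $a_j\le1/w_{\tau,j}\le1/\eta$ and $\rho_j\ge1/n\ge\eta$. These terms contribute at most $3\Lambda\beta$.
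\end{itemize}
Altogether,
\begin{equation}\label{eq:lost}
H_0-H_T\le H_0/4+3\Lambda\beta+rn\Lambda\eta.
\end{equation}

\emph{Information kept.} Let $N_j$ be the number of flagged arrivals of $j$. It is determined by $\xi$ and $\F_T$. The expected number of flagged noise arrivals is at most $\beta/\gamma$, so $\E\sum_jN_j\le2\beta/\gamma$. Now evaluate all quantities at time $T$. We have $w_{T,j}\ge N_j/\rho_j$. By Lemma~\ref{lem:ei} and \eqref{eq:phi},
\[
rK_T\ge\sum_j\frac{N_j}{\rho_j}(a_j-2m_j).
\]
By Lemma~\ref{lem:posterior}, $\sum_jN_ja_j/\rho_j$ is the conditional expectation of the number of flagged planted arrivals. Its mean is therefore $\beta$. The sum $\sum_jN_jm_j/\rho_j$ is at most $(2/t)\sum_jN_j$ on $G_T$, and it is always at most $\sum_jw_{T,j}m_j\le n$. Hence
\[
rH_T\ge\beta-\frac{8\beta}{t\gamma}-2n\eta\ge\frac\beta2-2n\eta.
\]
Substituting into \eqref{eq:lost} gives $(1+6r\Lambda)H_T\ge\frac34H_0-O(n\Lambda\eta)$. As $r\Lambda\ge1$, this yields
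\[
I(\xi;\F_T)=H_0-H_T\le\Bigl(1-\frac1{10r\Lambda}\Bigr)H_0+O(n\eta).
\]

\emph{The final interval.} Let $U$ be the set of elements of $S$ planted after time $T$. The rest of the trace is generated from $\F_T$, $U$, and fresh randomness. So $I(\xi;\F_1)$ exceeds $I(\xi;\F_T)$ by at most the entropy of $U$. Each element lies in $U$ with probability at most $\eta$, so this entropy is $O(n\Lambda\eta)$.
\end{proof}

\section{Concentration of marginals}\label{sec:conc}

This section proves Theorem~\ref{thm:conc}. By Lemma~\ref{lem:posterior}, the trace has intensities $\lambda_j=\rho_j+m_{w_\tau}(j)$. We use it to drive a family of field processes.

\begin{definition}
Fix $\theta\in(0,1]$ and let $z_j=\theta/\rho_j$. The \emph{field process of speed $\theta$} starts at $v_0=\one$. At an arrival of $j$, the coordinate $v_j$ increases by $z_j$. Between arrivals, it decreases at the rate
\[
d_j=\frac{\lambda_jz_j}{1+z_jm_v(j)}.
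\]
\end{definition}

For $\theta=1$ the solution is $v=w$, with $d_j=1$. We will only run these processes while their coordinates stay bounded away from zero.

Let $F=f/g$, where $f$ is any multiaffine polynomial. An arrival of $j$ changes $F(v)$ by exactly
\begin{equation}\label{eq:jump}
\Delta_jF=\frac{z_j\,\partial_jF}{1+z_jm_v(j)}.
\end{equation}
Between arrivals, $F(v)$ has derivative $-\sum_jd_j\partial_jF=-\sum_j\lambda_j\Delta_jF$. Thus $F(v_\tau)$ is a martingale. This applies to $m_v(A)$ and to expectations under $v\star\mu$.

\begin{lemma}[Two-sided bound]\label{lem:twosided}
Let $v$ be a field process. Let $\sigma\le T$ be a stopping time such that, almost surely,
\[
\int_0^\sigma\max_j\frac{d_j}{v_j}\,d\tau\le\Gamma,
\]
where $\Gamma\in[1,\Lambda]$ is a fixed number. With probability at least $1-\eta$, for all small $A$ and all $\tau\le\sigma$,
\[
m_{v_\tau}(A)\,\zeta_\tau(A)\le2\qquad\text{and}\qquad m_{v_\tau}(A)\ge e^{-C\Gamma}q(A).
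\]
\end{lemma}

\begin{proof}
Write $m=m_{v_\tau}$ and $X(A)=m(A)\zeta_\tau(A)$. By feasibility, $X(A)\le1$ at time $0$. Stop the process at $\sigma$, or at the first time when some small $A$ has $X(A)>2$, whichever comes first. Before stopping, $X(B)\le2$ for all small $B$. In particular, $m_j:=m(j)$ satisfies
\begin{equation}\label{eq:zm}
z_jm_j\le y_jm_j/t\le2/t.
\end{equation}

Fix a small set $A$. We may assume $q(A)>0$, since otherwise $m(A)=0$ at all times. Define
\[
b_j=\frac{m(A+j)}{m(A)},\qquad u_j=\frac{z_j(b_j-m_j)}{1+z_jm_j},\qquad\delta_j=\frac{|b_j-m_j|}{\max(b_j,m_j)}\le1.
\]
By \eqref{eq:jump}, an arrival of $j$ multiplies $m(A)$ by $1+u_j$. Between arrivals, $\log m(A)$ has derivative $-\sum_j\lambda_ju_j$. Since $\lambda_j|u_j|=d_j|b_j-m_j|$, Lemma~\ref{lem:hellinger} gives, up to the stopping time,
\begin{equation}\label{eq:energy}
\int\sum_j\lambda_j|u_j|\,\delta_j\,d\tau\le C\Gamma.
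\end{equation}

We will twice apply the following consequence. Suppose that predictable numbers $J_j$ satisfy
\begin{equation}\label{eq:J}
|J_j|\le2|u_j|\qquad\text{and}\qquad|J_j|\le C\delta_j/t.
\end{equation}
Let $M$ be the stopped martingale that jumps by $J_j$ at each arrival of $j$ and has derivative $-\sum_j\lambda_jJ_j$ in between. Its jumps are at most $C/t$ in absolute value. By \eqref{eq:energy}, its predictable quadratic variation is at most $C\Gamma/t$. So \eqref{eq:freedman} gives
\begin{equation}\label{eq:tail}
\P\bigl[\sup\nolimits_\tau|M_\tau|\ge1\bigr]\le2e^{-ct/\Gamma}.
\end{equation}

\emph{Upper bound.} Let $\zeta=\zeta_\tau(A)$. Let $\zeta^j\le\zeta$ be the value it would take after an arrival of $j$. Set
\[
J_j=\begin{cases}\zeta^j\,m(A)\,u_j&\text{if }u_j>0,\\ \zeta\, m(A)\,u_j&\text{if }u_j\le0.\end{cases}
\]
An arrival of $j$ changes $X(A)$ to $\zeta^jm(A)(1+u_j)$, which is at most $X(A)+J_j$. Between arrivals, $X(A)$ has derivative $-\sum_j\lambda_j\zeta m(A)u_j\le-\sum_j\lambda_jJ_j$. Therefore $X_\tau(A)\le1+M_\tau$.

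We check \eqref{eq:J}. The first bound follows from $X(A)\le2$. If $u_j\le0$, then $|u_j|\le z_jm_j\delta_j\le2\delta_j/t$, which gives the second bound.

Now suppose $u_j>0$, so that $j\notin A$. Choose a feasible $x$ attaining $\zeta^j$. Then $x^A=\zeta^j$, $x\ge Y_\tau$, and $x_j\ge y_j$. Because $x$ is feasible and $x\ge Y_\tau$, every small $B$ satisfies $m(B)x^B\le X(B)\le2$. Lemma~\ref{lem:extension} then gives $m(A+j)x^{A+j}\le C$. Hence
\[
J_j\le\zeta^jz_j\,m(A+j)\,\delta_j\le\frac{m(A+j)\,x^{A+j}}t\,\delta_j\le\frac{C\delta_j}t .
\]
Thus \eqref{eq:tail} applies. Except with probability $2e^{-ct/\Gamma}$, we have $X(A)<2$ up to and including the stopping time.

\emph{Lower bound.} This time let $\bar u_j=\min(u_j,2/t)$ and $J_j=\bar u_j-\bar u_j^2$. By \eqref{eq:zm}, $|\bar u_j|\le2/t\le1/2$, so $J_j\le\log(1+u_j)$.

If $b_j\le2m_j$, then $|u_j|\le4\delta_j/t$ and $u_j=\bar u_j$, by \eqref{eq:zm}. If $b_j>2m_j$, then $\delta_j>1/2$. In both cases,
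\[
|\bar u_j|\le4\delta_j/t\qquad\text{and}\qquad u_j-\bar u_j\le2\delta_j|u_j|.
\]
Consequently \eqref{eq:J} holds, and $u_j-J_j\le3\delta_j|u_j|$. By \eqref{eq:energy},
\[
\log\frac{m(A)}{q(A)}\ge M_\tau-\int\sum_j\lambda_j(u_j-J_j)\,d\tau\ge M_\tau-C\Gamma.
\]
By \eqref{eq:tail}, this is at least $-1-C\Gamma$ up to the stopping time, except with probability $2e^{-ct/\Gamma}$.

Finally, take a union bound over the at most $(n+1)^\ell$ small sets. The total failure probability is at most $4(n+1)^\ell e^{-cC_2\Lambda}\le\eta$ when $C_2$ is large. Outside this event the process is not stopped before $\sigma$, and both bounds hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
For (a), apply Lemma~\ref{lem:twosided} with $\theta=1$ and $\sigma=T$. Here $d_j/w_{\tau,j}\le1/(1-\tau)$, so we may take $\Gamma=\Lambda$. The upper bound for $A=\{j\}$ reads $m_{w_\tau}(j)\le2/y_j=2\rho_j/t$.

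For (b), let $\sigma$ be the first time at which the inequality in (a) fails, or $T$ if it never fails. Let $v$ be the field process of speed $1/4$. Before $\sigma$ we have $\lambda_j\le2\rho_j$, and so $d_j\le1/2$. It follows that
\[
v_j\ge\frac12+\frac{Y_j}{4t}.
\]
Lemma~\ref{lem:twosided} applies with $\Gamma=1$. With probability at least $1-\eta$, we have $m_v(A)\ge c\,q(A)$ for all small $A$, up to time $\sigma$. On this event, for $j\notin B$ and $|B|<\ell$,
\[
q(B+j)\,Y^B\le C(4t)^{|B|}\,v^Bm_v(B+j)\le Ct^{\ell-1}m_v(j).
\]
The last step is the inequality $\P_{v\star\mu}[B+j\subseteq S]\le\P_{v\star\mu}[j\in S]$, divided by $v_j$. Together with \eqref{eq:rates} and $v_j\ge1/2$, this gives
\[
\sum_j\lambda_j\le2\sum_j\rho_j\le Ct^\ell\bigl(1+\E_{v\star\mu}|S|\bigr).
\]

The process $\E_{v\star\mu}e^{\alpha|S|}$ is a nonnegative martingale. By Lemma~\ref{lem:ei}, it starts at a value at most $e^{2\alpha k}$. By Doob's inequality it stays below $e^{2\alpha k}/\eta$ with probability at least $1-\eta$. Jensen's inequality then gives $\E_{v\star\mu}|S|\le2k+r\Lambda$.

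So with probability at least $1-3\eta$, we have $\sigma=T$, and the total intensity stays below $D:=C(k+\Lambda)t^\ell$ on $[0,T]$. The number of arrivals before the intensity first exceeds $D$ is stochastically dominated by a Poisson variable of mean $D\ge\Lambda$. That variable exceeds $e^2D$ with probability at most $\eta$. Finally, by \eqref{eq:rates}, an arrival occurs after time $T$ with probability at most $(n+3nt)\eta=O(n\Lambda^2\eta)$.
\end{proof}

\section{Mixing from a worst-case start}\label{sec:cold}

In this section $\mu$ is supported on $\binom{[n]}k$, and $t=8eC_1k$, with $C_1$ from Lemma~\ref{lem:extension}. Fix $S,S'$ in the support of $\mu$, and let $W$ be their multiset union. Write $w=w_1$.

\begin{lemma}\label{lem:moments}
Under $\P_W$, the expectation of $g(w)$ is at most $2$, and the expected number of arrivals is $O(k^{2\ell})$.
\end{lemma}

\begin{proof}
Split $w=w'+w''$, where $w'$ comes from the noise arrivals and $w''$ from the planted ones. Let $w'_{\tau,j}$ be the contribution of the noise up to time $\tau$. It jumps by $1/\rho_j$ at rate $\rho_j$, so $1-\tau+w'_{\tau,j}$ is a martingale. Different coordinates never jump together, so products over distinct coordinates are martingales too. Hence
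\begin{equation}\label{eq:unbiased}
\E_W(w')^B=1\qquad\text{for every }B\subseteq[n].
\end{equation}

The vector $w''$ is supported on $S\cup S'$ and satisfies $w''\le2Y_1/t$. As $Y_1$ is feasible, $(w'')^A\le(2/t)^{|A|}\zeta_0(A)$, and this bound is not random. Lemma~\ref{lem:extension} at $v=\one$ gives $q(A)\zeta_0(A)\le(C_1|A|)^{|A|}$. Expanding $g$ around $w'$ and using \eqref{eq:unbiased},
\[
\E_Wg(w)=\E_W\sum_{A\subseteq S\cup S'}(w'')^A\,\partial_Ag(w')
\le1+\sum_{a\ge1}\binom{2k}a\Bigl(\frac{2C_1a}t\Bigr)^a\le\sum_{a\ge0}\Bigl(\frac{4eC_1k}t\Bigr)^a=2.
\]

For the second claim, split a set $B$ with $|B|<\ell$ into $B_1=B\cap(S\cup S')$ and $B_2=B\setminus B_1$. Then $Y_1^B\le\zeta_0(B_1)\,t^{|B_2|}(w')^{B_2}$. We also have $q(B_1)\zeta_0(B_1)\le1$. For fixed $B_1$, the sum of $q(B_1\cup B_2)$ over disjoint sets $B_2$ of size $b$ is at most $k^bq(B_1)$. By \eqref{eq:unbiased},
\[
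\sum_{|B|<\ell}q(B)\,\E_WY_1^B\le\sum_{a+b<\ell}(2k)^a(tk)^b=O\bigl((tk)^{\ell-1}\bigr).
\]
The rates are nondecreasing in time, and $\sum_{j\notin B}q(B+j)\le kq(B)$. By \eqref{eq:rates}, the expected number of noise arrivals is at most
\[
t\Bigl(1+2k\sum_{|B|<\ell}q(B)\,\E_WY_1^B\Bigr)=O\bigl((tk)^\ell\bigr)=O(k^{2\ell}).
\]
There are also $2k$ planted arrivals.
\end{proof}

\begin{proposition}\label{prop:doeblin}
For a suitable cap $s=O(k^{2\ell})$, we have $P(S,S')\ge\mu(S')/8$.
\end{proposition}
\begin{proof}
Let $s$ be twice the bound on the expected number of arrivals in Lemma~\ref{lem:moments}. Let $\mathcal O$ be the event that there are at most $s$ arrivals, so that $\P_W[\mathcal O]\ge1/2$. By Lemma~\ref{lem:posterior} and the Cauchy--Schwarz inequality,
\[
\frac{P(S,S')}{\mu(S')}\ge\E_\emptyset\Bigl[\one_{\mathcal O}\frac{w^Sw^{S'}}{g(w)}\Bigr]\ge\E_W\Bigl[\frac{\one_{\mathcal O}}{g(w)}\Bigr]\ge\frac{\P_W[\mathcal O]^2}{\E_Wg(w)}\ge\frac18.
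\]
The second expression is read as zero where $w^S=0$. Elsewhere $g(w)>0$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

We first show that a round can be simulated without scanning the ground set.

\begin{lemma}\label{lem:time}
Apart from its call, a round with cap $s$ takes expected time $O(s^\ell\log(2s)\log n)$.
\end{lemma}
\begin{proof}
Maintain the list of all sets $B$ of arrived elements with $|B|<\ell$. It has $N=O(s^{\ell-1})$ members. Generate candidate pairs $(B,j)$, with $j\notin B$, at rate $t\,\hq(B+j)Y^B$. Using a search tree over the list and the prefix sums of the table, each candidate costs $O(\log n)$ time. Keep a candidate only if $B$ is the maximizer in the definition of $\rho_j$, with ties broken in a fixed order. The kept candidates are exactly the noise arrivals.

To test a candidate, scan the list in random order until a better set is found. If $B$ is the $a$-th best set for $j$, the scan has expected length $O(N/a)$. Such candidates occur at rate at most $\rho_j$. So the expected number of scan steps per unit time is $O(N\log(2N))\sum_j\rho_j$. The integral of $\sum_j\rho_j$ until the round ends has expectation at most $s+1$. A planted arrival needs one full scan, and each set is inserted in the list once.
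\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=c(\epsilon/n)^4$ for a small constant $c$. Take $t$ as in Section~\ref{sec:entropy}, take $s$ from Theorem~\ref{thm:conc}(b), and let $R=\lceil10r\Lambda^2\rceil$.

First ignore the cap. Every state of the chain has law $\mu$, and the output of a round depends on its input only through the trace. Apply Theorem~\ref{thm:contraction} to each round, with $\xi=S_0$. Since the entropy of $S_0$ is at most $n$,
\[
I(S_0;S_1)\le n\Bigl(1-\frac1{10r\Lambda}\Bigr)^R+O(n\Lambda^2\eta)=O(n\Lambda^2\eta).
\]
By Pinsker's inequality, the law of $(S_0,S_1)$ is within $\epsilon/2$ of $\mu\otimes\mu$ when $c$ is small. By stationarity, the Markov property, and the triangle inequality, the law of $(S_0,\dots,S_M)$ is within $M\epsilon/2$ of $\mu^{\otimes(M+1)}$.

By Theorem~\ref{thm:conc}(b), the cap is exceeded in one of the $MR$ rounds with probability $O(MRn\Lambda^2\eta)\le M\epsilon/2$. The running time follows from Lemma~\ref{lem:time}.
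\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cold}]
Stationarity follows from Lemma~\ref{lem:posterior}, and the bound on $P$ is Proposition~\ref{prop:doeblin}. Each round therefore shrinks the total variation distance to $\mu$ by a factor $7/8$. The running time follows from Lemma~\ref{lem:time}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ndpp}]
The marginals are $q(A)=\det K_{A,A}$, where $K=L(I+L)^{-1}$. It is known that NDPPs are $1/2$-FLC \cite{AASV21}; here is a direct check. With $u=(I+L)^{-1}e_j$,
\[
K_{jj}=(u+Lu)^\top Lu\ge\|Lu\|^2=\sum_iK_{ij}^2 .
\]
So for every $a\in\R^n$,
\[
\Var\Bigl(\sum_{j\in S}a_j\Bigr)=\sum_ja_j^2K_{jj}-\sum_{i,j}a_ia_jK_{ij}K_{ji}\le\sum_ja_j^2\Bigl(K_{jj}+\sum_iK_{ij}^2\Bigr)\le2\sum_ja_j^2K_{jj}.
\]
A field $w$ replaces $L$ by $\diag(w)^{1/2}L\diag(w)^{1/2}$, which is again an NDPP kernel. This proves \eqref{eq:cov} with $r=2$.

An NDPP on $s$ elements can be sampled exactly in $\Ot(s^\omega)$ operations by the factorization method of Poulson \cite{Pou20}, used recursively as in \cite{ALV22}. Split the ground set into halves $1$ and $2$, and sample the first half from the marginal kernel $K_{11}$. Let $D$ be the diagonal indicator matrix of its unselected elements. Then sample the second half from the conditional marginal kernel $K_{22}-K_{21}(K_{11}-D)^{-1}K_{12}$.

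Computing $K$, the table, and $S_0$ thus takes $\Ot(n^\omega)$ time. By Theorem~\ref{thm:main} with $\ell=2$, each further sample takes $\Ot(k^\omega+k^2)$ expected time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oracle}]
Let $f(A)$ be the empirical frequency of $A\subseteq S$ among $O(n^\ell\log(n/\epsilon))$ samples. By Bernstein's inequality, with probability at least $1-\epsilon$ we have $|f(A)-q(A)|\le q(A)/4+n^{-\ell}/8$ for all small $A$. Then $\hq=\frac43f+\frac16n^{-\ell}$, raised to at least $1/n$ on singletons, is a marginal table. Draw one more sample $S_0$.

It remains to implement the calls. Let $d=\lceil r\rceil$. If $k\le d$, enumerate the $k$-subsets of the domain. Otherwise use the down-up walk for $\pi=w\star\mu$ that resamples $d$ uniformly chosen elements of the current set. A step costs $O(s^d)$ queries. As $\pi$ is $1/d$-FLC, a step contracts the KL divergence to $\pi$ by a factor $1-1/\binom kd$ \cite[Theorem~5]{AJKPV21}.

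Start this walk at the input set of the round. Given the trace, that set has law $\pi$, so the initial divergence has expectation at most $s$. After $\Ot(k^d)$ steps, the expected total variation error is at most $\epsilon/R$. Replace the exact calls by these walks one at a time, starting from the last call. Each replaced call is then reached by the exact chain, and the total added error is at most $M\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $p=\lfloor n/\ell\rfloor$, and identify $\ell p$ of the elements with $[\ell]\times\mathbb Z_p$. Choose a uniformly random permutation $\pi$ of $\mathbb Z_p$. Let $\mu$ be uniform on the sets $\{(i,x_i):i\in[\ell]\}$ with
\[
\pi(x_1)+x_2+\dots+x_\ell=0 .
\]
By Cauchy--Schwarz, every distribution on $\ell$-sets satisfies \eqref{eq:cov} with constant $\ell\le r$. So $\mu$ is $\alpha$-FLC. Its marginals of order less than $\ell$ do not depend on $\pi$.

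The sample $S_0$ reveals $\pi$ at one point $a$. A call can be simulated by testing the at most $s^\ell$ subsets of size $\ell$ of its domain for membership in the support. Treat the output as one more test. Each test with $x_1\ne a$ is a guess for $\pi(x_1)$. Fix $S_0$ and the algorithm's randomness, and follow the run in which all these guesses are answered negatively. A union bound shows that some guess is correct with probability at most $(Qs^\ell+1)/(p-1)$. On the other hand, $S_1$ must lie in the support and have $x_1\ne a$ with probability at least $3/4-1/p$. Hence $Qs^\ell=\Omega(n)$.
\end{proof}

\section{Deferred proofs}\label{sec:defer}

\begin{proof}[Proof of Lemma~\ref{lem:ei}]
Let $p$ and $p'$ be the single-element marginals of $v\star\mu$ and $v\star\nu$. The function $u\mapsto\log\E_{v\star\mu}\prod_{j\in S}u_j^\alpha$ is concave. It lies below its tangent at $\one$, which is $\alpha\sum_jp_j(u_j-1)$. Taking $v=\one$ and $u=e\one$ gives the first claim. By the Donsker--Varadhan formula, for every $u\in\R^n_{>0}$,
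\[
\KL(v\star\nu\,\|\,v\star\mu)\ge\alpha\sum_j\bigl(p'_j\log u_j-p_j(u_j-1)\bigr).
\]
The supremum over $u$ is $\alpha\sum_j\phi(p_j',p_j)$. The second claim follows by homogeneity of $\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hellinger}]
Consider first the effect of conditioning $v\star\mu$ on one element $i$ with marginal in $(0,1)$. Multiply $v_i$ by $e^\theta$, and let $\theta$ run from $0$ to $\infty$. Let $p$ and $\Sigma$ be the marginals and the covariance matrix along this path, ignoring elements of zero marginal. Then $dp_j/d\theta=\Sigma_{ij}$. By \eqref{eq:cov}, $\Sigma\diag(p)^{-1}\Sigma\preceq r\Sigma$. Therefore
\[
\Bigl\|\frac{d\sqrt p}{d\theta}\Bigr\|_2^2=\frac14\sum_j\frac{\Sigma_{ij}^2}{p_j}\le\frac r4\,p_i(1-p_i).
\]
Since $dp_i=p_i(1-p_i)\,d\theta$, the path of $\sqrt p$ has length at most
\[
\frac{\sqrt r}2\int_0^1\frac{dx}{\sqrt{x(1-x)}}=\frac{\pi\sqrt r}2 .
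\]

Now condition on the elements of $A$ one at a time. Each conditional distribution satisfies \eqref{eq:cov}, so $\sqrt p$ moves by at most $\pi\ell\sqrt r/2$ in total. For $j\notin A$, the marginal starts at $v_jm_j$ and ends at $v_jb_j$. For $j\in A$, we have $b_j=0$ and $v_jm_j\le1$. Hence
\[
\sum_jv_j\bigl(\sqrt{b_j}-\sqrt{m_j}\bigr)^2\le\pi^2\ell^2r/4+\ell .
\]
To finish, use $(b-m)^2\le4\max(b,m)(\sqrt b-\sqrt m)^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extension}]
Let $a=|A|$, and set the coordinates of $x$ outside $A$ to zero. For $u\ge0$ define
\[
G(u)=\frac{g(v+ux)}{g(v)}=\sum_{B\subseteq A}m_v(B)\,x^Bu^{|B|}.
\]
Sample $S$ from $(v+ux)\star\mu$, whose marginals we call $p$. Mark each $i\in S$ independently with probability $f_i=ux_i/(v_i+ux_i)$. The marked set equals $B$ with probability $m_v(B)x^Bu^{|B|}/G(u)$. Let $J$ be its size and $e(u)=\E J$. By the law of total variance, \eqref{eq:cov}, and $r\ge1$,
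\[
\Var J\le\sum_ip_i\bigl(f_i(1-f_i)+rf_i^2\bigr)\le r\,e(u).
\]
Equivalently, $\E[J(J-r)]\le e(u)^2$.

Put $\kappa=\ell+1-r\in(0,1]$. We have $J-r\ge\kappa$ whenever $J>\ell$. Thus
\[
\kappa\,e(u)\le e(u)^2+(\ell+1)\,\E\bigl[J\,\one[J\le\ell]\bigr].
\]
By the hypothesis and $G(u)\ge1$, the last expectation is at most
\[
2\sum_{j\ge1}j\binom aju^j\le2au\exp(au).
\]
Choose $C_1\ge1$ so that $2(\ell+1)C_1^{-1}\exp(1/C_1)<\kappa^2/4$. Then for $0\le u\le1/(C_1a)$ we have $\kappa\,e(u)-e(u)^2<\kappa^2/4$, which excludes $e(u)=\kappa/2$. The function $e(u)$ is continuous and vanishes at $0$, so $e(u)<\kappa/2\le1/2$ on this whole interval.

At $u=1/(C_1a)$ we obtain $1/G(u)=\P[J=0]\ge1/2$. Hence $m_v(A)x^Au^a\le G(u)-1\le1$, which is the claim.
\end{proof}

\end{document}
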